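\documentclass[a4paper,11pt]{article}
\usepackage[sc]{mathpazo}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amsfonts,amssymb,a4wide,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem*{df}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand*{\C}{\mathbb{C}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\N}{\mathbb{N}}
\newcommand*{\Q}{\mathbb{Q}}
\newcommand*{\F}{\mathcal{F}}
\newcommand*{\cA}{\mathcal{A}}
\newcommand*{\cB}{\mathcal{B}}
\newcommand*{\cK}{\mathcal{K}}
\newcommand*{\cS}{\mathcal{S}}
\newcommand*{\bS}{\overline{\mathcal{S}}}
\newcommand*{\fe}{\mathfrak{e}}
\newcommand*{\fs}{\mathfrak{s}}
\newcommand*{\CSP}{\#\mathrm{CSP}}
\DeclareMathOperator{\Hol}{Holant}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
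\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ad}{ad}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{A complexity dichotomy for partition functions\\ and skew-partition functions on regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We determine the complexity of partition functions of edge-coloring models, and of the skew-partition functions of Regts and Sevenster, on $d$-regular graphs. The number of colors is arbitrary and the weights are arbitrary complex algebraic numbers. For $d\geq 3$, a skew-partition function is either identically zero or \#P-hard. An ordinary partition function is either \#P-hard or equivalent to an explicit weighted homomorphism problem, whose complexity is known. Both results follow from a theorem on Holant problems over arbitrary finite domains. That theorem also gives a dichotomy, on all graphs, for every finite set of tensors containing a symmetric tensor of order at least three that needs all the colors. The main tool comes from invariant theory: after passing to a closed orbit, the complex conjugate of a tensor is a Zariski limit of gadgets. As an application, the cycle partition polynomial is \#P-hard at $-4,-6,-8,\ldots$.

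\medskip
\noindent\textbf{M.S.C. [2020]} Primary 68Q17, 15A72; Secondary 05C31, 14L24
\end{abstract}

\section{Introduction}
De la Harpe and Jones \cite{HJ} brought the vertex models of statistical mechanics into graph theory. In the terminology of Szegedy \cite{Sz7}, a \emph{$k$-color edge-coloring model} is a sequence $h=(h^n)_{n\in\N}$, where $h^n$ is a symmetric $n$-linear form on $\C^k$. Its \emph{partition function} is
\begin{equation}\label{eq:pf}
p_h(G):=\sum_{\phi:E(G)\to[k]}\ \prod_{v\in V(G)}h^{\deg(v)}\Big(\bigotimes_{a\in\delta(v)}e_{\phi(a)}\Big),
\end{equation}
where $[k]=\{1,\ldots,k\}$, $\delta(v)$ is the set of half-edges at $v$, and $e_1,\ldots,e_k$ is the standard basis. Functions of this form count matchings, proper edge colorings and Eulerian orientations. In computer science, evaluating $p_h$ is called a Holant problem with symmetric signatures over a domain of size $k$. Regts and Sevenster \cite{RS17} introduced a symplectic counterpart, the \emph{skew-partition function} $s_h$. Here the $h^n$ are skew-symmetric and the edges carry a symplectic form.

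It is now well understood which graph parameters arise in these ways \cite{Sz7,DGLRS12,S15,RS17}. Recently Whistler \cite{Wh26} proved that the mixed partition functions of \cite{RS21}, which combine the two constructions, are exactly the normalized parameters with exponentially bounded edge-connection rank. Much less is known about which of these parameters can be computed efficiently. Regts and Sevenster \cite[Section 6]{RS17} asked whether there is a complexity dichotomy for skew-partition functions. They noted that the complexity was unknown even for their main example, the cycle partition polynomial at negative even integers.

For ordinary partition functions with two colors, a dichotomy was proved by Cai, Guo and Williams \cite{CGW16}. For two colors and tensors without symmetry, the real case is due to Shao and Cai \cite{SC20}, the case of sets closed under conjugation to Guan, Shao and Tang \cite{GST26}, and the complex case to Liu, Meng and Wang \cite{LMW26}. See \cite{Liu26} for cubic bipartite graphs. With more colors, the dichotomies that we know of make strong extra assumptions. Cai and Chen \cite{CC17} assume that all equality tensors are present. Cai, Guo and Williams \cite{CGW16b} treat one tensor of order three that is invariant under all permutations of the colors. If all tensors of order one are present, Cai and Ihm \cite{CI26} treat symmetric tensors with three colors, and Li \cite{Li26} treats one real symmetric tensor of order three with four colors.

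In this paper we prove a dichotomy on regular graphs for every degree, every number of colors and all complex algebraic weights, without auxiliary tensors. In degree at least three, a skew-partition function is zero or \#P-hard (Theorem \ref{thm:skew}). An ordinary partition function is \#P-hard unless it is a spin model in disguise, and then its complexity is given by the theorem of Cai, Chen and Lu \cite{CCL13} (Theorem \ref{thm:ord}). Both statements follow from Theorem \ref{thm:main}, which also covers regular bipartite graphs and a large class of problems on irregular graphs. We do not obtain a dichotomy for all models on irregular graphs; see Section \ref{sec:remarks}.

The chief obstacle with complex weights is that a gadget cannot be glued to its complex conjugate, so there is no positivity to exploit. We show that this obstacle can be removed. If a pair of symmetric or skew-symmetric tensors is a critical point in the sense of Kempf and Ness \cite{KN79}, then so are all its tensor powers, up to scaling. It follows that the conjugate tensors lie in the Zariski closure of the set of gadgets. A Lie algebra argument then shows that a positive definite operator in this closure that really couples two edges forces \#P-hardness. The only symmetric or skew-symmetric tensors of order at least three that can avoid this are the equality tensors.

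Closed orbits and the Kempf--Ness theorem have been applied to tensor networks before \cite{DGLRS12,DR13,AMN23,CY25}. In particular, the description of the \emph{linear span} of the gadgets that we use goes back to Schrijver \cite{S08} and to Draisma and Regts \cite{DR13}. What is new here is the passage to the Zariski closure and its use in polynomial-time reductions. One step of our Lie algebra argument resembles the second-order perturbation gadgets of Hamiltonian complexity, cf.\ \cite{PM21}.

\medskip
\noindent{\bf Organization.}
Section \ref{sec:def} contains the definitions and the main results. In Section \ref{sec:martin} we apply them to the cycle partition polynomial and to two other examples. Section \ref{sec:framework} develops the framework of gadgets and their limits, and this is where invariant theory enters. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}. Section \ref{sec:remarks} lists what remains open.

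\section{Definitions and main results}\label{sec:def}
Graphs may have loops and multiple edges. A tensor or a subspace is \emph{algebraic} if it is defined over $\overline{\Q}$. The tensors defining a computational problem are algebraic and are not part of the input, so all computations take place in a fixed number field. Reductions are polynomial-time Turing reductions.

\subsection{Networks}
Let $V=\C^q$. A \emph{tensor over $V$} is an element of a tensor product of copies of $V$ and $V^*$. We call the factors $V$ \emph{upper legs} and the factors $V^*$ \emph{lower legs}. The \emph{order} of the tensor is its number of legs, and the sequence of factors is its \emph{type}. The identity in $V\otimes V^*$ is called a \emph{wire}.

Let $\F$ be a set of tensors over $V$. An \emph{$\F$-network} consists of finitely many wires and copies of members of $\F$, in which some disjoint pairs of an upper and a lower leg are joined. The remaining legs are \emph{open}. The \emph{value} of the network is the tensor obtained by contracting all joined pairs. The network is \emph{closed} if it has no open legs. The problem $\Hol(\F)$ is to compute the value of a given closed $\F$-network. Wires can be removed from a closed network at the cost of a power of $q$.

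\begin{df}
A \emph{pair} over $V$ consists of algebraic tensors $f\in V^{\otimes d}$ and $g\in (V^*)^{\otimes d'}$ with $d,d'\geq1$, each of which is symmetric or skew-symmetric. Two pairs with the same orders and symmetries, possibly over different spaces, are \emph{equivalent} if they give the same value to every closed network without wires. A pair is \emph{minimal} if it is not equivalent to a pair over a space of smaller dimension.
\end{df}

A closed $\{f,g\}$-network without wires is a bipartite graph with degrees $d$ and $d'$ on the two sides, with an ordering of the edges at each vertex. Every pair is equivalent to a minimal one. The minimal pair lives on $V=0$ precisely when all nonempty networks of this kind have value zero.

For a model $h$ as in \eqref{eq:pf}, take $V=(\C^k)^*$, $f=h^d$ and $g=\sum_i e_i\otimes e_i$. Then $\Hol(f,g)$ is the problem of computing $p_h$ on $d$-regular graphs.

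Now let $h=(h^n)$ be a sequence of skew-symmetric forms on $\C^{2\ell}$, let $V=(\C^{2\ell})^*$, and let $g=\sum_{i=1}^{\ell}(e_{i+\ell}\otimes e_i-e_i\otimes e_{i+\ell})$. The skew-partition function $s_h$ vanishes on graphs with a vertex of odd degree. For any other graph $G$, choose an Eulerian orientation. Order the half-edges at each vertex so that they are alternately incoming and outgoing. Pairing the first with the second, the third with the fourth, and so on, splits the edges into some number $c$ of circuits. Put $h^{\deg(v)}$ at each vertex $v$, and put $g$ on each arc with its first leg at the head. Then $s_h(G)$ is $(-1)^c$ times the value of this network; it is independent of the choices \cite[Proposition 1]{RS17}. Any other orientation and ordering changes the value of the network by a sign that is easy to compute. So for even $d$, computing $s_h$ on $d$-regular graphs is equivalent to $\Hol(h^d,g)$.

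\subsection{Main results}
For a symmetric $q\times q$ matrix $A$, write
\[
\hom(G,A):=\sum_{\psi:V(G)\to[q]}\ \prod_{uv\in E(G)}A_{\psi(u)\psi(v)}.
\]
More generally, let $\Phi$ be a finite set of functions of several variables over a finite domain. An instance of $\CSP(\Phi)$ is a product of members of $\Phi$ applied to tuples of variables. The task is to sum this product over all assignments. We use the following two results.
\begin{itemize}
\item (Bulatov and Grohe \cite{BG05}.) Let $M$ be a symmetric block-diagonal matrix whose blocks have positive rational entries. If some block has rank at least two, then computing $\hom(\cdot,M)$ is \#P-hard.
\item (Cai and Chen \cite{CC17}.) If the functions in $\Phi$ have algebraic values, then $\CSP(\Phi)$ is solvable in polynomial time or \#P-hard.
\end{itemize}
For the problem of computing $\hom(\cdot,A)$, Cai, Chen and Lu \cite{CCL13} give an explicit and decidable description of the two cases.

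Fix a basis of $V$ and an integer $d$, and put $\zeta=e^{2\pi \mathrm{i}/d}$. To a tensor $T$ of order $n$ we associate the function on $([q]\times\Z/d\Z)^n$ given by
\begin{equation}\label{eq:tilde}
\widetilde T\big((i_1,a_1),\ldots,(i_n,a_n)\big):=T_{i_1\ldots i_n}\,\zeta^{\varepsilon_1a_1+\cdots+\varepsilon_na_n}.
\end{equation}
Here $\varepsilon_j=1$ if the $j$-th leg is lower and $\varepsilon_j=-1$ otherwise. We write $\widetilde\F=\{\widetilde T\mid T\in\F\}$. For a symmetric matrix $A$, regarded as a bilinear form, $\widetilde A$ is the matrix with entries $A_{ij}\zeta^{a+b}$.

In degree at most two the problems above are trivial. In higher degree we have the following.

\begin{theorem}\label{thm:skew}
Let $d\geq3$ and let $h$ be a sequence of algebraic skew-symmetric forms on $\C^{2\ell}$. Then $s_h$ vanishes on all nonempty $d$-regular graphs, or computing $s_h$ on $d$-regular graphs is \#P-hard.
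\end{theorem}

\begin{theorem}\label{thm:ord}
Let $d\geq3$ and let $h$ be an algebraic $k$-color edge-coloring model. Then computing $p_h$ on $d$-regular graphs is \#P-hard, or there is a nonsingular symmetric algebraic $q\times q$ matrix $A$, with $0\leq q\leq k$, such that
\begin{itemize}
\item[(i)] $p_h(G)=\hom(G,A)$ for every $d$-regular graph $G$,
\item[(ii)] computing $p_h$ on $d$-regular graphs is polynomial-time equivalent to computing $\hom(\cdot,\widetilde A)$ on all graphs.
\end{itemize}
In particular, the problem is solvable in polynomial time or \#P-hard.
\end{theorem}

Both are consequences of our main theorem, whose proof occupies Sections \ref{sec:framework} and \ref{sec:proof}.

\begin{theorem}\label{thm:main}
Let $(f,g)$ be a minimal pair over $V\neq0$ in which $f$ has order $d\geq3$. Then $\Hol(f,g)$ is \#P-hard, or $V$ has an algebraic basis $v_1,\ldots,v_q$ such that
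\begin{itemize}
\item[(i)] $f=\sum_{i=1}^q v_i^{\otimes d}$,
\item[(ii)] for every finite set $\F$ of algebraic tensors over $V$ that contains $f$ and $g$, the problem $\Hol(\F)$ is polynomial-time equivalent to $\CSP(\widetilde\F)$, where $\widetilde\F$ is formed in this basis.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:dich}
\begin{itemize}
\item[(a)] For every pair $(f,g)$, the problem $\Hol(f,g)$ is solvable in polynomial time or \#P-hard. If $f$ is skew-symmetric of order at least three, then it is \#P-hard unless all nonempty closed networks without wires have value zero.
\item[(b)] Let $\F$ be a finite set of algebraic tensors that contains a minimal pair $(f,g)$ with $f$ of order at least three. Then $\Hol(\F)$ is solvable in polynomial time or \#P-hard.
\end{itemize}
\end{corollary}
\begin{proof}
Part (b) follows from Theorem \ref{thm:main} and \cite{CC17}. For (a), we may assume that the pair is minimal and that $V\neq0$. If both orders are at most two, the networks are unions of paths and cycles. Otherwise apply (b), after exchanging $V$ and $V^*$ if necessary. For the last statement, note that a skew-symmetric $f$ cannot satisfy (i) of Theorem \ref{thm:main}.
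\end{proof}

Theorem \ref{thm:skew} is a special case of (a). We derive Theorem \ref{thm:ord} in Section \ref{sec:finish}. In (b), the other members of $\F$ are arbitrary and the graphs need not be regular. So the equality constraints in the theorem of Cai and Chen may be replaced by any minimal pair with $d\geq3$.

\section{Evaluations of the cycle partition polynomial}\label{sec:martin}
The cycle partition polynomial $J(G,x)$ is the sum of $x^{|\mathcal P|}$ over all partitions $\mathcal P$ of the edges of $G$ into circuits. By work of Bollob\'as \cite{Bol},
\begin{equation}\label{eq:bol}
J(G,-2\ell)=\sum_{H_1,\ldots,H_\ell}(-2)^{c(H_1)+\cdots+c(H_\ell)}.
\end{equation}
The sum runs over the ordered partitions of $E(G)$ in which each $H_i$ is a union of $c(H_i)\geq0$ vertex-disjoint cycles. It is shown in \cite[Section 3]{RS17} that $J(\cdot,-2\ell)=s_h$ for a sequence $h$ of skew-symmetric forms on $\C^{2\ell}$ with integer coefficients. The next corollary answers the question about these evaluations raised there. For the directed polynomial, see \cite{MM13}.

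\begin{corollary}\label{cor:martin}
Let $r\geq2$ and $\ell\geq 1$. On nonempty $2r$-regular graphs, $J(\cdot,-2\ell)$ is zero if $\ell<r$ and \#P-hard if $\ell\geq r$.
\end{corollary}
\begin{proof}
If $\ell<r$, the sum \eqref{eq:bol} is empty. If $\ell\geq r$, the graph with one vertex and $r$ loops has value $(-2)^r\ell(\ell-1)\cdots(\ell-r+1)\neq0$, and Theorem \ref{thm:skew} applies.
\end{proof}

We mention two more examples. First, the skew-symmetric forms of order $2\ell$ on $\C^{2\ell}$ form a one-dimensional space. So by Corollary \ref{cor:martin}, every algebraic $h$ with $\ell\geq2$ and $h^{2\ell}\neq0$ has a \#P-hard skew-partition function. For $\ell\leq2$ this settles the complexity on all graphs: $s_h$ is \#P-hard if $h^4\neq0$, and otherwise it vanishes on graphs with a vertex of degree greater than two.

Second, a Lie algebra with an invariant nondegenerate symmetric form determines a pair, consisting of the skew-symmetric structure tensor of order three and the form. The values of the networks make up its weight system on vertex-oriented cubic graphs. If the data are algebraic, then by Corollary \ref{cor:dich} this weight system is zero or \#P-hard. For a simple Lie algebra $\mathfrak g$ with the Killing form, the graph with three parallel edges has value $\pm\dim\mathfrak g$, so the weight system is \#P-hard.

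\section{Framework}\label{sec:framework}
Throughout this section $(f,g)$ is a pair over $V\neq0$, with orders $d$ and $d'$. An \emph{operator} is a linear map from a tensor product of copies of $V$ and $V^*$ to itself. We regard operators, and linear maps between two such products, as tensors.

\subsection{Gadgets and their limits}
A \emph{gadget} is an $\{f,g\}$-network. It can be built from the empty network by \emph{steps} of three kinds: adding a copy of $f$, of $g$ or of a wire; joining two open legs; and reordering the open legs. It has \emph{width at most $w$} if this can be done without ever having more than $w$ open legs.

Let $\cS_w$ be the set of complex multiples of values of gadgets of width at most $w$, and let $\cS=\bigcup_w\cS_w$. We write $\overline{\cS_w}$ and $\bS$ for the Zariski closures, taken separately for each type. These are cones defined over $\overline\Q$.

\begin{df}
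A tensor is \emph{available} if it lies in $\overline{\cS_w}$ for some $w$.
\end{df}

Available tensors lie in $\bS$. We do not know whether the converse holds. We shall do our algebra in $\bS$, but only available tensors will be used in reductions.

\begin{lemma}\label{lem:closure}
\begin{itemize}
\item[(a)] The value of a network of tensors from $\bS$ lies in $\bS$. The value of a network of available tensors is available.
\item[(b)] The Zariski closure of a semigroup generated by finitely many available operators consists of available operators.
\item[(c)] Let $A\in\bS$ be an operator with $\rk A^2=\rk A$. Then $\bS$ contains the projection onto $\im A$ along $\ker A$, and the operator that inverts $A$ on $\im A$ and vanishes on $\ker A$. Both are available if $A$ is. If $A$ is positive semidefinite, then $\bS$ also contains all real powers $A^u$, taken to be zero on $\ker A$.
\end{itemize}
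\end{lemma}
\begin{proof}
Substituting gadgets of bounded width into a fixed network gives gadgets of bounded width. Since contraction is a polynomial map, (a) follows by taking closures. A product of any number of gadgets of width at most $w$, each with $n$ inputs and $n$ outputs, has width at most $w+2n$. This gives (b).

For (c), the closure in $\GL(\im A)$ of the positive powers of $A$ is a closed subsemigroup, and hence a group. So it contains the identity and the inverse of $A$. If $A$ is positive semidefinite, this group consists of the operators that act by scalars on the eigenspaces of $A$ and satisfy all multiplicative relations among its nonzero eigenvalues. The powers $A^u$ are of this kind.
\end{proof}

The next lemma is a general form of polynomial interpolation.

\begin{lemma}\label{lem:interpolation}
Let $\F$ be a finite set of algebraic tensors containing $f$ and $g$, and let $T$ be algebraic and available. Then $\Hol(\F\cup\{T\})$ reduces to $\Hol(\F)$.
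\end{lemma}
\begin{proof}
Let $T\in\overline{\cS_w}$, and consider a closed network with $n\geq1$ copies of $T$. Its value is a linear function of $T^{\otimes n}$. Every homogeneous polynomial of degree $n$ that vanishes on $\cS_w$ vanishes at $T$. Hence $T^{\otimes n}$ is a linear combination of tensors $S^{\otimes n}$, where $S$ is the value of a gadget of width at most $w$. It suffices to find such a combination in polynomial time, since we can then substitute each of these gadgets for all copies of $T$ and call the oracle.

Represent $S^{\otimes n}$ by the list of monomials of degree $n$ in the entries of $S$. There are at most $(n+1)^{q^w}$ of these. We keep a list of gadgets, starting with the empty network. Suppose that one step, applied to a listed gadget, gives a gadget with at most $w$ open legs whose $n$-th power is not in the span of the $n$-th powers of the listed gadgets of that type. Then we add it to the list. The process stops after $N=n^{O(1)}$ additions.

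Each step acts linearly on values, and therefore on their $n$-th powers. By induction on the number of steps, the $n$-th powers of the listed gadgets span those of all gadgets of width at most $w$. Each listed gadget is built in at most $N$ steps, so its entries have $O(N)$ bits. The span tests and the final coefficients are therefore obtained in polynomial time by Gaussian elimination.
\end{proof}

For invertible operators, membership in $\bS$ does imply availability.

\begin{lemma}\label{lem:units}
Let $P$ be an algebraic available operator with $P^2=P$. Let $T\in\bS$ satisfy $T=PTP$ and $\rk T=\rk P$. Then $T$ is available.
\end{lemma}
\begin{proof}
Put $X=\im P$. Let $\Sigma\subseteq\GL(X)$ consist of twice the identity and of all invertible restrictions $PSP|_X$, where $S$ is the value of a gadget. Let $\Gamma$ be the Zariski closure in $\GL(X)$ of the group $\la\Sigma\ra$. It contains the nonzero scalars, and it contains $T|_X$ because $\GL(X)$ is open in $\End(X)$. We claim that $\Gamma$ is the closure of the group generated by a finite subset of $\Sigma$. That closure is also the closure of the semigroup generated by the subset, so the claim and Lemma \ref{lem:closure}(b) prove the lemma.

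All elements of $\Sigma$ are defined over one number field $F$. For finite $\Sigma'\subseteq\Sigma$, let $\Gamma(\Sigma')$ be the closure of $\la\Sigma'\ra$. Choose $\Sigma_0$ so that $\Gamma(\Sigma_0)$ has maximal dimension, and let $N$ be its identity component. Then $N$ is the identity component of $\Gamma(\Sigma')$ for every finite $\Sigma'\supseteq\Sigma_0$. Hence $N$ is normal in $\Gamma$, and each $\la\Sigma'\ra$ has finite image in $\Gamma/N$.

The quotient $\Gamma/N$ is a linear algebraic group over $F$, so these images are finite subgroups of one group $\GL_n(F)$. By Minkowski's theorem their orders are bounded. If $\Sigma'\supseteq\Sigma_0$ has an image of maximal order, then $\Gamma(\Sigma')$ contains $\Sigma$, and so it equals $\Gamma$.
\end{proof}

\subsection{Balanced pairs and adjoints}
A Hermitian inner product on $V$ gives an antilinear map $T\mapsto T^*$ on tensors that exchanges upper and lower legs. It commutes with contraction, and on linear maps it is the usual adjoint. Regard $f$ as a map $(V^*)^{\otimes(d-1)}\to V$ and $g$ as a map $V\to(V^*)^{\otimes(d'-1)}$, and put
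\[
\rho_f:=ff^*,\qquad\sigma_g:=g^*g.
\]
These are positive semidefinite operators on $V$. Since $f$ and $g$ are symmetric or skew-symmetric, it does not matter which leg is singled out.

\begin{df}
The pair $(f,g)$ is \emph{balanced} if, for some Hermitian inner product on $V$, the operator $\rho_f$ is invertible and $\sigma_g$ is a positive multiple of $\rho_f$.
\end{df}
When a pair is balanced, we always use such an inner product. It need not be algebraic.

Let $W$ be a Hermitian space and let $R$ be a direct sum of tensor spaces over $W$. A point $x\in R$ is \emph{critical} if $\la\xi x,x\ra=0$ for all $\xi$ in the Lie algebra of $\GL(W)$. We need two facts from the theory of Kempf and Ness \cite{KN79,Wal17}. An orbit of $\GL(W)$ is closed if and only if it contains a critical point. The stabilizer of a critical point is closed under taking adjoints. For $x=(f,g)$ we have $\la\xi x,x\ra=\tr(\xi(d\rho_f-d'\sigma_g))$, so
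\begin{equation}\label{eq:critical}
(f,g)\text{ is critical if and only if }d\rho_f=d'\sigma_g.
\end{equation}

\begin{lemma}\label{lem:balanced}
If $(f,g)$ is minimal, then the closure of its $\GL(V)$-orbit contains a balanced pair that is equivalent to $(f,g)$.
\end{lemma}
\begin{proof}
Working over $\overline\Q$, choose a point $(f_0,g_0)$ of the orbit closure whose orbit has minimal dimension. Its orbit is closed, also over $\C$. It is a pair with the same symmetries as $(f,g)$. It is equivalent to $(f,g)$, because the values of closed networks are invariant polynomials.

Moving a point in its orbit amounts to changing the inner product, so $(f_0,g_0)$ is critical for some inner product. The space $V_0=\im\rho_{f_0}$ is the smallest subspace with $f_0\in V_0^{\otimes d}$, and hence it is algebraic. Restricting $g_0$ to $V_0$ gives an equivalent pair over $V_0$. By minimality $V_0=V$, and \eqref{eq:critical} shows that $(f_0,g_0)$ is balanced.
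\end{proof}

The following proposition is what allows us to handle complex weights.

\begin{proposition}\label{prop:adjoint}
If $(f,g)$ is balanced, then $\bS$ is closed under taking adjoints.
\end{proposition}
\begin{proof}
We show that $f^*\in\bS$; the proof for $g^*$ is the same. By Lemma \ref{lem:closure}(a), it then follows that $\cS^*\subseteq\bS$. This suffices, because taking adjoints is a homeomorphism for the Zariski topology.

Fix $r\geq1$ and let $W=V^{\otimes r}$. Regard $f^{\otimes r}$ as an element of $W^{\otimes d}$ and $g^{\otimes r}$ as an element of $(W^*)^{\otimes d'}$. These tensors are again symmetric or skew-symmetric. Their operators $\rho$ and $\sigma$ are $\rho_f^{\otimes r}$ and $\sigma_g^{\otimes r}$, which are positive multiples of each other. By \eqref{eq:critical}, there is $c>0$ such that
\[
x=(f^{\otimes r},c\,g^{\otimes r})\in R:=W^{\otimes d}\oplus(W^*)^{\otimes d'}
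\]
is critical. So the orbit of $x$ under $\GL(W)$ is closed, and its stabilizer is closed under adjoints. The latter implies that the stabilizer fixes $t:=(f^{\otimes r})^*=(f^*)^{\otimes r}$.

Therefore $\gamma x\mapsto\gamma t$ is a well-defined equivariant morphism on the orbit of $x$. As the orbit is closed, it extends to a polynomial map $R\to(W^*)^{\otimes d}$. Applying the Reynolds operator, we may take the extension to be equivariant. By the first fundamental theorem for $\GL(W)$, cf.\ \cite[Section 5.3]{GW09}, every equivariant polynomial map is a linear combination of maps given by networks. If a network has value $S$ at $(f,g)$, then its value at $x$ is a multiple of $S^{\otimes r}$. We conclude that
\[
(f^*)^{\otimes r}\in\operatorname{span}\{S^{\otimes r}\mid S\in\cS\cap(V^*)^{\otimes d}\}.
\]
In other words, every homogeneous polynomial of degree $r$ that vanishes on $\cS\cap(V^*)^{\otimes d}$ vanishes at $f^*$. This holds for all $r$, and $\cS$ is a cone, so $f^*\in\bS$.
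\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
In Sections \ref{sec:hard} and \ref{sec:structure} the pair $(f,g)$ is balanced, so Proposition \ref{prop:adjoint} applies.

\subsection{A criterion for hardness}\label{sec:hard}
Let $V=H_1\oplus\cdots\oplus H_m$ be an orthogonal decomposition into nonzero \emph{blocks}, with projections $p_1,\ldots,p_m$. Put
\[
E_n:=\sum_{i=1}^m p_i^{\otimes n},\qquad E:=E_2.
\]
We can apply $E$ to any two legs of a tensor, upper or lower. This removes the components in which these legs lie in different blocks, and we say that it \emph{ties} the two legs. In particular, $E_n$ is obtained by tying $n$ wires together.

\begin{proposition}\label{prop:hard}
Suppose that $E$ is algebraic and available, and that $\bS$ contains a tensor $C=\sum_iC_i$, where each $C_i$ is a positive definite operator on $H_i\otimes H_i^*$. If some $C_i$ is not of the form $\alpha\otimes\beta$ with $\alpha\in\End(H_i)$ and $\beta\in\End(H_i^*)$, then $\Hol(f,g)$ is \#P-hard.
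\end{proposition}
\begin{proof}
The plan is to find in $\bS$ a diagonal operator that simulates a hard spin model.

Let $\cB_n=\bigoplus_i\End(H_i)^{\otimes n}$, an algebra of operators on $V^{\otimes n}$ with unit $E_n$. We call its $n$ tensor factors \emph{sites}, and write $x_i$ for the $i$-th component of $x\in\cB_n$. The invertible elements of $\cB_n$ that lie in $\bS$ form a closed subsemigroup of the group of units, and hence an algebraic group $K_n$. Let $L_n\subseteq\cB_n$ be its Lie algebra. Both are closed under adjoints. Taking logarithms, we see that for $j\geq1$,
\begin{equation}\label{eq:curve}
\text{if an analytic curve in $\cB_n\cap\bS$ has the form $E_n+u^jx+O(u^{j+1})$, then $x\in L_n$.}
\end{equation}

On $\End(H_i)$ we use the normalized trace $\overline{\tr}(a)=\tr(a)/\dim H_i$, the symmetric bilinear form $(a,b)=\overline{\tr}(ab)$, and the inner product $(a,b^*)$. The operator $\sum_i(\dim H_i)p_i$ is a partial trace of $E$, so its inverse lies in $\bS$. Hence, for $n\geq2$, the normalized trace at one site maps $\cB_n\cap\bS$ into $\cB_{n-1}\cap\bS$. Adding a site that carries the identity, and tying it to the others, maps $\cB_n\cap\bS$ into $\cB_{n+1}\cap\bS$. These maps and the permutations of the sites are linear and preserve units. By \eqref{eq:curve} they preserve the Lie algebras.

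For $n\geq2$, let $L_n^0$ be the space of elements of $L_n$ whose trace at each site is zero. We first show that
\begin{equation}\label{eq:nonzero}
L_2^0\neq0.
\end{equation}
Transposition identifies $\End(H_i^*)$ with $\End(H_i)$, and this only reorders legs. So by Lemma \ref{lem:closure}(c), the powers $C^u$ give a curve in $\cB_2\cap\bS$ that passes through $E_2$ at $u=0$. Its derivative $x\in L_2$ corresponds to $\log C$. Let $\pi_j$ take the normalized trace at site $j$ and put the identity there. Then $(1-\pi_1)(1-\pi_2)x\in L_2^0$. If this element were zero, each $\log C_i$ would have the form $a\otimes1+1\otimes b$, and then $C_i=e^a\otimes e^b$. This proves \eqref{eq:nonzero}.

Next we show that
\begin{equation}\label{eq:contract}
\text{the spaces $L_n^0$ are closed under contraction.}
\end{equation}
By this we mean the following. Let $I,J,I'$ be disjoint nonempty sets of sites. Let $x\in L^0_{|I|+|J|}$ act on $I\cup J$, and let $y\in L^0_{|J|+|I'|}$ act on $J\cup I'$. Extend both by the identity to $I\cup J\cup I'$. Then $\overline{\tr}_J(xy)\in L^0_{|I|+|I'|}$. In each block, this element is the contraction of $x_i$ and $y_i$ along $J$ with respect to the form $(\cdot,\cdot)$.

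To prove it, consider the two curves $\overline{\tr}_J(e^{ux}e^{\pm uy})$, which lie in $\bS$. Their linear terms vanish, since $\overline{\tr}_Jx=\overline{\tr}_Jy=0$. By \eqref{eq:curve}, their quadratic terms lie in $L_{|I|+|I'|}$, and the difference of these terms is $2\,\overline{\tr}_J(xy)$. Its trace at each site is zero, because this holds for $x$ and $y$. This proves \eqref{eq:contract}.

Using the form $(\cdot,\cdot)$, we may view $x\in L^0_{2n}$ as a family of linear maps from $\End(H_i)^{\otimes n}$ to itself. Composition is then a contraction. So $L_{2n}^0$ is closed under polynomials without constant term, and we obtain:
\begin{equation}\label{eq:spectral}
\begin{array}{l}
\text{if $x\in L_{2n}^0$ is self-adjoint as a family of maps, then $L^0_{2n}$ contains the orthogonal}\\
\text{projection onto each eigenspace of $x$ with a nonzero eigenvalue.}
\end{array}
\end{equation}

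Let $\fe_i\subseteq\End(H_i)$ be the smallest subspace such that $x_i\in\fe_i\otimes\End(H_i)^{\otimes(n-1)}$ for all $n\geq2$ and all $x\in L_n^0$. It consists of traceless operators and is closed under adjoints. By \eqref{eq:nonzero}, some $\fe_i$ is nonzero. Choose an orthonormal basis $(T_{i\alpha})_\alpha$ of $\fe_i$ consisting of Hermitian operators. We claim that
\begin{equation}\label{eq:casimir}
\Omega:=\sum_i\sum_\alpha T_{i\alpha}\otimes T_{i\alpha}\in L_2^0.
\end{equation}
Indeed, let $x\in L_n^0$ and write $x_i=\sum_ja_j\otimes b_j$ with the $b_j\in\End(H_i)^{\otimes(n-1)}$ orthonormal. Contracting $x$ with $x^*$ along all sites but the first gives $\sum_ja_j\otimes a_j^*$ in block $i$. As a map, this is positive semidefinite and its image is the span of the $a_j$. A finite sum of such elements therefore has image $\fe_i$ in block $i$, for all $i$ at once. By \eqref{eq:spectral}, the orthogonal projection onto $\bigoplus_i\fe_i$ lies in $L_2^0$, and this projection is $\Omega$.

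Placing $\Omega$ on the sites $1,2$ and on the sites $1,3$ and taking the commutator, we get
\begin{equation}\label{eq:bracket}
\sum_i\sum_{\alpha,\beta}[T_{i\alpha},T_{i\beta}]\otimes T_{i\alpha}\otimes T_{i\beta}\in L_3^0.
\end{equation}
By the definition of $\fe_i$, it follows that $\fe_i$ is a Lie algebra. Being closed under adjoints, it is the orthogonal direct sum of its center and of simple ideals, each closed under adjoints. We choose the bases $(T_{i\alpha})$ in accordance with these decompositions. Now we can show:
\begin{equation}\label{eq:commuting}
\begin{array}{l}
\text{for $k=1$ or $k=2$, there is a nonzero $A\in L_{2k}$ with $A_i=\sum_\alpha B_{i\alpha}\otimes B_{i\alpha}$, where}\\
\text{for each $i$ the $B_{i\alpha}$ are commuting traceless Hermitian operators on $H_i^{\otimes k}$.}
\end{array}
\end{equation}
If all $\fe_i$ are abelian, take $k=1$ and $A=\Omega$. Otherwise, contract two copies of \eqref{eq:bracket} along their first sites. The numbers $([T_{i\alpha},T_{i\beta}],T_{i\gamma})$ are skew-symmetric in $\alpha,\beta,\gamma$. So after reordering the sites we obtain an element $Q\in L_4^0$ that acts on $\fe_i\otimes\fe_i$ as
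\[
Q_i=\sum_\gamma\ad T_{i\gamma}\otimes\ad T_{i\gamma}
\]
and vanishes on the orthogonal complement. The maps $\ad T_{i\gamma}$ are self-adjoint. The Casimir operator $\Delta_i=\sum_\gamma(\ad T_{i\gamma})^2$ vanishes on the center of $\fe_i$, and acts on each simple ideal $\fs$ as a scalar $c_\fs>0$. Let $c$ be the largest of the $c_\fs$, over all blocks. We have
\[
2Q_i=\sum_\gamma(\ad T_{i\gamma}\otimes1+1\otimes\ad T_{i\gamma})^2-\Delta_i\otimes1-1\otimes\Delta_i.
\]
Hence $Q_i\geq-c$. Moreover, the eigenspace of $Q_i$ for $-c$ consists of the $\fe_i$-invariant tensors in the sum of the spaces $\fs\otimes\fs'$ with $c_\fs=c_{\fs'}=c$. By Schur's lemma, it is spanned by the tensors
\[
\Omega_\fs:=\sum_{\alpha:\,T_{i\alpha}\in\fs}T_{i\alpha}\otimes T_{i\alpha}\qquad(\fs\subseteq\fe_i,\ c_\fs=c).
\]
By \eqref{eq:spectral}, the element $A=\sum_{\fs:\,c_\fs=c}\Omega_\fs\otimes\Omega_\fs/\dim\fs$ lies in $L_4^0$. The $\Omega_\fs$ are traceless Hermitian operators on $H_i^{\otimes2}$, and they commute because distinct ideals commute. This proves \eqref{eq:commuting}, with $k=2$.

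For each $i$, choose an orthonormal basis of $H_i^{\otimes k}$ consisting of common eigenvectors of the $B_{i\alpha}$. Call all these vectors $\xi_1,\ldots,\xi_t$, and write $u\sim v$ if $\xi_u$ and $\xi_v$ come from the same block. For $u\sim v$, the operator $A$ multiplies $\xi_u\otimes\xi_v$ by $a_{uv}=\sum_\alpha b_{\alpha u}b_{\alpha v}$, where $b_{\alpha u}$ is the real eigenvalue of $B_{i\alpha}$ at $\xi_u$. A nonzero traceless Hermitian operator has two distinct eigenvalues. So there are $u_0\sim v_0$ with
\begin{equation}\label{eq:strict}
a_{u_0u_0}+a_{v_0v_0}-2a_{u_0v_0}=\sum_\alpha(b_{\alpha u_0}-b_{\alpha v_0})^2>0.
\end{equation}

The elements of $\cB_{2k}$ that multiply each $\xi_u\otimes\xi_v$, $u\sim v$, by a nonzero scalar symmetric in $u$ and $v$ form a torus. Its intersection with $K_{2k}$ is a closed subgroup, whose Lie algebra contains $(a_{uv})$. The Lie algebra of a closed subgroup of a torus is defined by linear equations with integer coefficients. So it contains an integer point $(n_{uv})$ that also satisfies the strict inequality in \eqref{eq:strict}. Put $M_{uv}=2^{n_{uv}}$ if $u\sim v$, and $M_{uv}=0$ otherwise. Then
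\[
D:=\sum_{u,v}M_{uv}\,P_u\otimes P_v\in K_{2k},
\]
where $P_u$ is the orthogonal projection of $V^{\otimes k}$ onto $\C\xi_u$. The block of $M$ that contains $u_0$ and $v_0$ has rank at least two. So computing $\hom(\cdot,M)$ is \#P-hard by \cite{BG05}.

Given a graph $G$ without isolated vertices, put a copy of $D$ on each edge and assign its two tensor factors to the two ends. At each vertex, compose the factors assigned to it in some fixed order and take the trace. This is a closed $\{D\}$-network with value $\hom(G,M)$.

By Lemma \ref{lem:units} with $P=E_{2k}$, we have $D\in\overline{\cS_w}$ for some $w$. The tensors in $\overline{\cS_w}$ that give the value $\hom(G,M)$ on all these networks form a variety defined over $\overline\Q$. It contains $D$, so by the Nullstellensatz it contains an algebraic tensor. Applying Lemma \ref{lem:interpolation} to that tensor, we see that computing $\hom(\cdot,M)$ reduces to $\Hol(f,g)$.
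\end{proof}

\subsection{The structure of $f$}\label{sec:structure}
\begin{proposition}\label{prop:structure}
Let $(f,g)$ be balanced, with $d\geq3$. Then $\Hol(f,g)$ is \#P-hard, or $V$ has an algebraic basis $v_1,\ldots,v_q$ such that $f=\sum_iv_i^{\otimes d}$ and $E=\sum_ip_i\otimes p_i$ is available, where $p_i$ is the $i$-th coordinate projection.
\end{proposition}
\begin{proof}
We will construct a decomposition of $V$ to which Proposition \ref{prop:hard} can be applied. We do not know that $f^*$ is available. For this reason we work with a whole irreducible family through $f^*$, in which the gadgets are dense.

Let $Y$ be an irreducible component of $\bS\cap V^{\otimes d}$ that contains $f$. Then $Y^*$ is an irreducible component of $\bS\cap(V^*)^{\otimes d}$ that contains $f^*$. Both are cones, and the elements of $\cS$ that they contain are dense in them.

Use coordinates with respect to an orthonormal basis. For $s\in Y$, $t\in Y^*$ and $\kappa\in[q]^{d-2}$, define maps $s_\kappa:V^*\to V$ and $t_\kappa:V\to V^*$ by $(s_\kappa)_{ab}=s_{ab\kappa}$ and $(t_\kappa)_{ba}=t_{ab\kappa}$. Then $(s^*)_\kappa=(s_\kappa)^*$. Put $\rho(s,t)=\sum_\kappa s_\kappa t_\kappa$, and let $U\subseteq Y\times Y^*$ be the open set on which $\rho(s,t)$ is invertible. It is irreducible, it contains $(f,f^*)$ because $\rho(f,f^*)=\rho_f$, and it is invariant under $(s,t)\mapsto(t^*,s^*)$.

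For $(s,t)\in U$, let $\cK(s,t)\subseteq\End(V)$ be the span of the operators
\begin{equation}\label{eq:generators}
s_\kappa t_\lambda\,\rho(s,t)^{-2}\,s_\mu t_\nu\qquad(\kappa,\lambda,\mu,\nu\in[q]^{d-2}).
\end{equation}
Summing over $\mu=\nu$ shows that $\cK(s,t)$ contains all $s_\kappa t_\lambda\rho(s,t)^{-1}$, and hence the identity. Also $\cK(s,t)^*=\cK(t^*,s^*)$. So the algebra $\cA$ generated by all the spaces $\cK(s,t)$ contains the identity and is closed under adjoints. We first show:
\begin{equation}\label{eq:blocks}
\begin{array}{l}
\text{there is an orthogonal decomposition $V=H_1\oplus\cdots\oplus H_m$ such that}\\
\text{$\cA=\bigoplus_i\End(H_i)$ and $f=\sum_iF_i$ with $F_i\in H_i^{\otimes d}$.}
\end{array}
\end{equation}

Write $\rho=\rho_f$, and write $z_{[j]}$ for the action of $z\in\End(V)$ on leg $j$. Let $z$ commute with $\cA$. Then $z$ commutes with each $f_\kappa f_\lambda^*\rho^{-1}$. Multiply this relation on the right by $f_\lambda$ and sum over $\lambda$, to get
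\[
zf_\kappa\sum_\lambda f_\lambda^*\rho^{-1}f_\lambda=f_\kappa\sum_\lambda f_\lambda^*\rho^{-1}zf_\lambda.
\]
The sum on the left is positive definite: the $f_\lambda$ have no common kernel, since $\rho$ is invertible and $f$ is symmetric or skew-symmetric. Hence there is $y\in\End(V)$ with $z_{[1]}f=y_{[2]}f$. By permuting legs, $z_{[i]}f=y_{[j]}f$ for all $i\neq j$. As $d\geq3$, it follows that $z_{[j]}f$ does not depend on $j$.

If $z'$ also commutes with $\cA$, then
\[
(zz')_{[1]}f=z_{[1]}z'_{[2]}f=z'_{[2]}z_{[1]}f=(z'z)_{[2]}f=(z'z)_{[1]}f.
\]
So $zz'=z'z$, because $\rho$ is invertible. The commutant of $\cA$ is thus commutative and closed under adjoints. It is therefore spanned by the projections $p_1,\ldots,p_m$ of an orthogonal decomposition $V=\bigoplus_iH_i$. The double commutant theorem gives $\cA=\bigoplus_i\End(H_i)$. Since $(p_i)_{[j]}f$ does not depend on $j$, we have $f=\sum_ip_i^{\otimes d}f$. This proves \eqref{eq:blocks}.

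Let $N=q^2$ and $\tau=(\tau_1,\ldots,\tau_N)\in U^N$. Form all products $X_1\cdots X_N$, where $X_j$ is one of the operators \eqref{eq:generators} for $\tau_j$. These products are the columns of a linear map
\[
Z(\tau):I\to\End(V),
\]
where $I$ is a tensor product of copies of $V$ and $V^*$ with one factor for each coordinate of the indices $\kappa,\lambda,\mu,\nu$. The tensor $Z(\tau)$ is the value of a network in the components of $\tau$ and the inverses $\rho(\tau_j)^{-1}$, so it lies in $\bS$. Its image is the product space $\cK(\tau_1)\cdots\cK(\tau_N)\subseteq\cA$.

A proper subspace of $\cA$ that contains the identity is not a right ideal. So it grows strictly when multiplied on the right by a suitable $\cK(s,t)$. As $\dim\cA\leq N$, the set
\[
U_0:=\{\tau\in U^N\mid\im Z(\tau)=\cA\}
\]
is nonempty. It is Zariski open in the irreducible variety $U^N$, and hence dense also in the Euclidean topology. Next we show that
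\begin{equation}\label{eq:Eavailable}
E=\sum_ip_i\otimes p_i\text{ is algebraic and available.}
\end{equation}
By density and rescaling, there is $\tau\in U_0$ whose components are values of gadgets. Then $Z=Z(\tau)$ is algebraic and available. The form $\tr(xy)$ identifies $\End(V)$ with its dual by a reordering of legs. So the same tensor defines a map $Z^T:\End(V)\to I^*$. Its kernel is the orthogonal complement $\cA^\perp$, because $\cA^*=\cA$.

The map $S_0=Z^*(Z^T)^*:I^*\to I$ lies in $\bS$. The operator $ZS_0Z^T$ is the product of two positive semidefinite operators with image $\cA$, so it has rank $\dim\cA$. Having this maximal rank is an open condition on $S_0$. Hence there is a value $S$ of a gadget such that $ZSZ^T$ has image $\cA$ and kernel $\cA^\perp$. By Lemma \ref{lem:closure}(c), the orthogonal projection onto $\cA$ is available. It is algebraic, since its image and kernel are. This projection is $x\mapsto\sum_ip_ixp_i$, which as a tensor is $E$. This proves \eqref{eq:Eavailable}.

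For $\tau\in U^N$, tie all four legs of the operator $Z(\tau)Z(\tau)^*$ on $\End(V)$. The result is a tensor $\sum_iC_i(\tau)\in\bS$, where $C_i(\tau)$ is the compression of this operator to $\End(H_i)=H_i\otimes H_i^*$. For $\tau\in U_0$, all $C_i(\tau)$ are positive definite. If one of them is not a product $\alpha\otimes\beta$, then $\Hol(f,g)$ is \#P-hard by Proposition \ref{prop:hard}, and we are done.

So assume that $C_i(\tau)$ is a product for all $i$ and all $\tau\in U_0$. Being a product is a closed condition, and $C_i(\tau)$ depends continuously on $\tau$. Hence $C_i(\tau)$ is also a product at the point $\tau$ with all $\tau_j=(f,f^*)$. Fix this $\tau$ and a block $H_i$. By \eqref{eq:blocks}, the $f_\kappa$ and $\rho$ are block-diagonal, and from now on we restrict them to this block.

Let $X$ run over the columns of $Z(\tau)$, restricted to $H_i$. In orthonormal coordinates, $C_i(\tau)$ has the entry $\sum_XX_{ab}\overline{X_{a'b'}}$ in row $(a,b)$ and column $(a',b')$. The map $\Psi(y)=\sum_XXyX^*$ has the same entry in row $(a,a')$ and column $(b,b')$. So $C_i(\tau)$ being a product means that $\rk\Psi\leq1$. By \eqref{eq:generators},
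\[
\Psi=(\Phi\Phi^*\,\Theta\,\Phi\Phi^*)^N,\qquad\text{where}\quad\Phi(y)=\sum_\kappa f_\kappa yf_\kappa^*\quad\text{and}\quad\Theta(y)=\rho^{-2}y\rho^{-2}.
\]
Here $\Phi^*$ is the adjoint of $\Phi$ for the Hilbert--Schmidt inner product, for which $\Theta$ is positive definite. It follows that $\rk\Phi=\rk\Psi\leq1$.

Now regard $F_i$ as a map $(H_i^*)^{\otimes(d-2)}\to H_i\otimes H_i$. The same rearrangement of entries, applied to $\Phi$, shows that $F_iF_i^*=\alpha\otimes\beta$ for some $\alpha,\beta\in\End(H_i)$. Both partial traces of $F_iF_i^*$ equal $\rho|_{H_i}$, so $\alpha$ and $\beta$ are invertible. Hence the image of $F_i$ is all of $H_i\otimes H_i$. But this image consists only of symmetric tensors or only of skew-symmetric tensors. Therefore $\dim H_i=1$, and $f$ is symmetric.

This holds for every $i$. The lines $H_i$ are algebraic, being the common eigenspaces of the algebraic algebra $\cA$. Each $F_i$ is nonzero, so $F_i=v_i^{\otimes d}$ for an algebraic vector $v_i$ that spans $H_i$.
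\end{proof}

\subsection{Completing the proofs}\label{sec:finish}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $(f_0,g_0)$ be the balanced pair given by Lemma \ref{lem:balanced}, and apply Proposition \ref{prop:structure} to it. If $\Hol(f_0,g_0)$ is \#P-hard, then so is $\Hol(f,g)$. Otherwise $f_0=\sum_iv_i^{\otimes d}$ for an algebraic basis $v_1,\ldots,v_q$, and $E$ is available for $(f_0,g_0)$.

Suppose that $\xi$ in the Lie algebra of $\GL(V)$ annihilates $f_0$. Since $d\geq3$, the coefficient of $v_j\otimes v_i^{\otimes(d-1)}$ in $\xi f_0$ is a nonzero multiple of the matrix entry $\xi_{ji}$. So $\xi=0$, and the orbit of $(f_0,g_0)$ has dimension $\dim\GL(V)$. Orbits in the boundary of the orbit of $(f,g)$ have smaller dimension than this. Hence the two pairs lie in the same orbit, and after an algebraic change of basis we may assume that they are equal. This proves (i).

Let $x_1,\ldots,x_q$ be the dual basis. We show that $f^\vee:=\sum_ix_i^{\otimes d}$ is available. The tensor $f^*\in\bS$ satisfies $f^*(v_i,\ldots,v_i)\neq0$ for all $i$, because the $v_i$ are orthogonal. So some value $t$ of a gadget satisfies $t_i:=t(v_i,\ldots,v_i)\neq0$ for all $i$. Tying all its legs gives $\sum_it_ix_i^{\otimes d}$. Contracting this with $f$ along $d-1$ legs gives the invertible operator $\sum_it_ip_i$. Its inverse is available, and applying the inverse to one leg of $\sum_it_ix_i^{\otimes d}$ gives $f^\vee$.

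By Lemma \ref{lem:interpolation}, $\Hol(\F\cup\{E,f^\vee\})$ reduces to $\Hol(\F)$. For $a\equiv b\pmod d$ with $a+b>0$, the tensor
\[
E_{a,b}:=\sum_iv_i^{\otimes a}\otimes x_i^{\otimes b}
\]
is the value of an $\{f,f^\vee,E\}$-network of size $O(a+b)$. To build it, take $\min(a,b)$ wires and $|a-b|/d$ copies of $f$ or $f^\vee$, and tie all the legs.

It remains to handle the congruence condition, which is what the roots of unity in \eqref{eq:tilde} do; see \cite{Lin22} for counting problems with such conditions. Consider an instance of $\CSP(\widetilde\F)$ with $n$ variables. Suppose that the variable $y$ occurs $a_y$ times at a lower leg and $b_y$ times at an upper leg. Summing over its coordinate in $\Z/d\Z$ gives a factor $d$ if $a_y\equiv b_y\pmod d$, and a factor $0$ otherwise. If all these congruences hold, the answer is $d^n$ times the value of the network in which each variable $y$ is replaced by $E_{a_y,b_y}$. An unused variable is replaced by the scalar $q$. So $\CSP(\widetilde\F)$ reduces to $\Hol(\F)$.

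Conversely, a closed $\F$-network without wires is such an instance, with one variable $y$ for each joined pair of legs and $a_y=b_y=1$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ord}]
Let $(f,g)$ be a minimal pair equivalent to $(h^d,\sum_ie_i\otimes e_i)$, over a space $V$ of dimension $q\leq k$. If $q=0$, take $A$ to be the empty matrix. Otherwise we may assume that (i) and (ii) of Theorem \ref{thm:main} hold. Put $A_{ij}=g(v_i,v_j)$. We saw in the proof above that $(f,g)$ is balanced, so $A$ is nonsingular. Since $f=\sum_iv_i^{\otimes d}$, we have
\[
p_h(G)=\hom(G,A)=d^{-|V(G)|}\hom(G,\widetilde A)
\]
for every $d$-regular graph $G$. In the other direction, computing $\hom(\cdot,\widetilde A)$ on all graphs is the problem $\CSP(\{\widetilde g\})$. It reduces to $\Hol(f,g)$ by Theorem \ref{thm:main}(ii).
\end{proof}

\section{Concluding remarks and questions}\label{sec:remarks}
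{\bf Irregular graphs.}
A model is \#P-hard on all graphs as soon as it is \#P-hard on $d$-regular graphs for one $d$. Corollary \ref{cor:dich}(b) gives a dichotomy on graphs of maximum degree at most $\Delta$ whenever some $h^d$ with $3\leq d\leq\Delta$ forms a minimal pair with the bilinear form on the edges. This leaves the models in which every $h^d$ with $d\geq3$ can be replaced, on $d$-regular graphs, by a tensor with fewer colors. For a general set of tensors, the condition for being critical is a sum of contributions from different tensors and legs, and it need not be inherited by tensor powers. So the proof of Proposition \ref{prop:adjoint} does not apply. Is every Holant problem with complex algebraic weights over a finite domain solvable in polynomial time or \#P-hard?

\medskip
\noindent{\bf Mixed partition functions.}
Evaluations of the characteristic polynomial are mixed partition functions \cite{RS21}, and they can be computed in polynomial time as determinants. So a classification of mixed partition functions has to accommodate an algorithm of a different kind. Our argument does not cover this case, since it needs traces rather than supertraces. By \cite{Wh26}, a dichotomy there would apply to all normalized graph parameters of exponentially bounded edge-connection rank that are given by algebraic models. Do determinants, Pfaffians and the tractable spin models account for all polynomial-time cases on regular graphs?

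\end{document}
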